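\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Gm}{{\mathbb{G}_{m,k}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Zr}{Z^{\mathrm{reg}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ord}{\operatorname{ord}}
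\newcommand{\SL}{\operatorname{SL}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{Hurwitz numbers in characteristic $p$ and Brauer trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The problem}
Let $G$ be a finite group, let $C_1,\ldots,C_n$ be the conjugacy classes of elements $\gamma_1,\ldots,\gamma_n$, and assume $2g-2+n>0$. The Hurwitz stack of $G$-covers with these local monodromies maps to $\cM_{g,n}$. In characteristic $0$ its degree is given by the formula of Frobenius,
\begin{equation}\label{Eq:Frob}
|G|^{2g-2}\,|C_1|\cdots|C_n|\sum_{\chi}\frac{\chi(\gamma_1)\cdots\chi(\gamma_n)}{\chi(1)^{2g-2+n}},
\end{equation}
where $\chi$ runs over the irreducible characters. Here covers need not be connected, and each is counted with weight $1/|\Aut|$. By \cite{SGA1} the formula remains true in characteristic $p\nmid|G|$.

When $p$ divides $|G|$, covers can become inseparable on reduction. Abramovich and Oort \cite{AO} completed the Hurwitz stack in mixed characteristic by means of stable maps, described an example of the resulting special fiber, and suggested a variant for Galois covers. A basic question about such a fiber is how many of the covers survive in it. For $p$-regular classes $C_j$, denote by $H_g(C_1,\ldots,C_n)$ the weighted number of tame $G$-covers of the geometric generic $n$-pointed curve of genus $g$ in characteristic $p$. For $(g,n)=(0,3)$ this is the number of three-point covers with good reduction. In general these numbers determine the finite quotients of the tame fundamental group of the generic curve.

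Most of what is known about good reduction concerns groups with cyclic Sylow $p$-subgroups. Raynaud \cite{Ray} gave a sufficient condition for it when $p^2\nmid|G|$, and Obus \cite{Ob17} extended this to all cyclic Sylow subgroups. For $p^2\nmid|G|$, Wewers \cite{We03} counted the three-point covers with a given stable reduction. To get a Hurwitz number from this one has to list certain wild covers, the tails. That was done for three-point covers with group $\SL_2(\FF_p)$ in \cite{BW}, and for some genus $0$ covers of degree $p$ with three or four branch points in \cite{BO}. Three-point covers of genus $0$ with a single ramification point in each branch fiber were treated by linear series, see \cite{Os08}.

In this paper we compute $H_g(C_1,\ldots,C_n)$ for {\em every group with cyclic Sylow $p$-subgroups, every genus and all classes}. The answer is in terms of modular representation theory. Each $p$-block $B$ of positive defect has a Brauer tree, with vertices $0,\ldots,e$. The vertex $i$ carries $\mu_i$ irreducible characters, which agree on $p$-regular elements. Let $\chi_i$ be one of them, and choose signs $\varepsilon_i$ which alternate along the edges. We attach to the vertices distinct algebraic numbers $t_i$, well defined up to an affine transformation, such that
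\begin{equation}\label{Eq:moments}
\sum_{i=0}^e\varepsilon_i\chi_i(1)\,t_i^{\,j}=0\qquad(0\le j<e)
\end{equation}
(Theorem \ref{Th:parameters}). Put
\begin{equation}\label{Eq:AW}
A_\gamma(T)=\sum_{i=0}^e\frac{\varepsilon_i\chi_i(\gamma)}{T-t_i},\qquad
W(T)=\sum_{i=0}^e\frac{1}{\mu_i(T-t_i)}.
\end{equation}
Our main result (Theorem \ref{Th:main}) is that {\em formula \eqref{Eq:Frob} holds in characteristic $p$ once the characters of each such block are replaced by the $e$ functions}
$$\psi_c(\gamma)=\frac{A_\gamma(c)}{\sqrt{-W'(c)}},\qquad W(c)=0.$$
Characters of defect zero are kept as they are. A multiple zero of $W$ contributes a residue instead.

The equations \eqref{Eq:moments} determine the $t_i$ when $e\le2$, and leave at most $(e-1)!$ possibilities in general. The right one is compatible with the Galois action on characters, and is given by a character sum over the tails of conductor $1/e$. This finite choice is the only input to the formula beyond the character table.

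Along the way we obtain the following, always for cyclic Sylow subgroups:
\begin{enumerate}
\item every tame cover of a totally degenerating curve in characteristic $p$ has an {\bf admissible limit} (Theorem \ref{Th:degeneration});
\item the number of three-point covers with {\bf bad reduction} is an explicit sum of residues at infinity (Corollary \ref{Cor:bad});
\item the {\bf character degrees} in a block are proportional to $\pm1/\prod_{j\ne i}(t_i-t_j)$, with parameters $t_i$ in the field of the character table.
\end{enumerate}
Statement (1) answers, for these groups, Osserman's question about good degeneration \cite{Os08}. Some cases of degree $p$ are in \cite{BO}, and Bouw \cite{Bo} showed that it fails for $(\ZZ/p)^2\rtimes\ZZ/5$. For unipotent blocks of groups of Lie type, formulas of the shape (3) come from Frobenius eigenvalues on Deligne--Lusztig varieties \cite{Lu} and from cyclotomic Hecke algebras \cite{BM}. Here (3) is proved without the classification of simple groups, and it applies equally to sporadic groups.

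The proof has two geometric parts. In equal characteristic, a maximum principle gives (1), so that the numbers $H_g$ come from a Frobenius algebra. In mixed characteristic, the tails define a filtration on the center of $\CC[G]$. We never list the tails. Instead we show that the filtration is multiplicative, and block theory then forces it to be generated by one element in each block.

\section{The depth of a cover}
\subsection{Definitions.}
From now on $k$ is an algebraically closed field of characteristic $p$, and the Sylow $p$-subgroups of $G$ are cyclic and nontrivial. A {\em $G$-cover} $Y\to X$ of a smooth pointed curve is a $G$-torsor away from the marked points, completed by normalization. In characteristic $p$ we require it to be tame. The group acts on the left on functions. Fix compatible primitive roots of unity $\zeta_l\in k$ for $p\nmid l$, and in characteristic $0$ a full compatible system lifting them. The {\em monodromy} at a point of $Y$ with ramification index $l$ and uniformizer $u$ is the element $\gamma$ of the stabilizer with $\gamma u\equiv\zeta_lu\bmod u^2$.

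Let $Z$ be the center of $\CC[G]$. We identify $f=\sum f(\gamma)\gamma\in Z$ with a class function, and a class with the sum of its elements. Put $\lambda(f)=f(1)/|G|$. Call $f$ {\em regular} if it is supported on $p$-regular elements, and let $\Zr$ be the space of regular elements. Given $f_1,\ldots,f_n\in Z$, a cover with monodromies $\gamma_j$ has {\em weight} $\prod f_j(\gamma_j)/|\Aut|$. This makes $H_g$ a multilinear form on $\Zr$. In characteristic $0$ the covers of an $n$-pointed line have total weight $\lambda(f_1\cdots f_n)$.

Let $K$ be an algebraically closed, spherically complete valued field of characteristic $0$ or $p$, with residue field $k$ and $|K^\times|=\mathbb R_{>0}$. We regard a $G$-cover $Y\to X$ over $K$ as a map of Berkovich curves, and use the standard facts about these in \cite{ABBR} and \cite[\S3]{CTT}. By the choice of $K$, all points other than $K$-points are of type $2$, and ``point'' will mean such a point. The directions $v$ at a point $x$ are the closed points of its residue curve $X_x$. {\em We assume that all the curves $X_x$ have genus $0$.}

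Let $y$ lie over $x$. The extension $\cH(y)/\cH(x)$ of completed residue fields is Galois with group the stabilizer $G_y$, and $Y_y\to X_x$ has degree $|G_y|$. Along a direction $w$ at $y$, distances are multiplied by the ramification index $d_w$ of $Y_y\to X_x$. The kernel $I_y$ of the action of $G_y$ on $Y_y$ is a $p$-group, whose order is the inseparable degree. We call $x$ and $y$ {\em wild} if $I_y\neq1$, and then denote by $P_y$ the subgroup of order $p$ in $I_y$. If $x$ is not wild, the curves $Y_y$ form a $G$-torsor over an open subset of $X_x$, the {\em residual cover}.

A {\em parameter} at $y$ is an element $u\in\cH(y)$ of norm $1$ whose reduction $\bar u$ is not a $p$-th power. If $z$ is a parameter at $x$, we norm the continuous differentials of $\cH(y)$ by $\|\xi\,dz\|=|\xi|$. This does not depend on $z$. For functions or forms, $a\approx b$ means that $a-b$ has smaller norm than $b$.

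\begin{lemma}\label{Lem:theta}
Let $y$ be wild and let $\pi$ generate $P_y$. Up to $\approx$, the form
$$\theta=\frac{du}{\pi u-u}$$
does not depend on the parameter $u$, and replacing $\pi$ by $\pi^j$ divides it by $j$.
\end{lemma}

{\bf Proof.} The field $\cH(y)$ is unramified over the closure of $K(u)$. Hence for $|\xi|\le1$ we have $|d\xi/du|\le1$ and
\begin{equation}\label{Eq:Taylor}
\pi\xi\equiv\xi+\frac{d\xi}{du}(\pi u-u)\mod(\pi u-u)^2.
\end{equation}
Indeed both sides are ring homomorphisms in $\xi$, which agree on the valuation ring of $K(u)$ and modulo the maximal ideal. In particular $\pi u\ne u$. Taking for $\xi$ another parameter gives the first claim. For the second, $\pi^ju-u=\sum_{l<j}\pi^l(\pi u-u)\approx j(\pi u-u)$. \qed

\begin{definition}
The {\em depth} at a wild point $x$ is $\delta(x)=\log\|\theta\|>0$. At other points we put $\delta(x)=0$. For a direction $v$, we denote by $\sigma_v$ minus the slope of $\delta$ along $v$.
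\end{definition}

This is a version of Kato's differential Swan conductor \cite{Kato} and of the different function of \cite{CTT}. We prove directly the properties that we need.

\subsection{Variation of the depth.}
Consider a wildly ramified Galois extension $k((u))/k((z))$ with group $I\subset G$, and let $\pi\in I$ have order $p$. Put $i(\gamma)=\ord(\gamma u/u-1)$. The {\em conductor} of the extension is its largest upper ramification break,
\begin{equation}\label{Eq:cond}
\sigma=\frac1{|I|}\Bigl(i(\pi)+\sum_{\gamma\ne1}i(\gamma)\Bigr).
\end{equation}
A tame extension has conductor $0$.

\begin{lemma}\label{Lem:slopes}
Along segments, $\delta$ is continuous and piecewise affine, and $P_y$ is locally constant on the wild locus. Moreover:
\begin{enumerate}
\item Let $x$ be wild, and write $\theta=c\,\xi\,dz$ with $c\in K$ and $|\xi|=1$. For $w$ over $v$ we have $\sigma_v=1+\ord_v(d\bar z)+\ord_w(\bar\xi)/d_w$. Hence $\sum_v(\sigma_v-1)=-2$.
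\item If $x$ is not wild, then $-\sigma_v$ is the conductor of the residual cover at $v$.
\item On a path tending to a marked point, $\delta$ is eventually constant. The constant is $0$ if and only if the monodromy is $p$-regular.
\end{enumerate}
\end{lemma}

{\bf Proof.} Fix $w$ over $v$, and choose rational functions $u,z$ reducing to uniformizers at $w,v$. They are coordinates on thin annuli in these directions. So at a point $y'$ near $y$ in the direction $w$, scalar multiples of $u$ and $z$ are parameters, and $\|dz\|=|z|$. The group $I_{y'}$ consists of those $\gamma$ fixing $w$ for which $\gamma\bar u/\bar u$ has value $1$ at $w$. It contains $I_y$, and for $y$ not wild it is the wild inertia group of the residual cover at $w$. If it is trivial then $\delta=0$ there. Otherwise the depth is
$$\log\left|\frac{du/u}{dz/z}\right|-\log\left|\frac{\pi u}{u}-1\right|,$$
evaluated at $y'$. This is affine near $y$ and tends to $\delta(x)$.

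A function of norm $1$ at $y$ has logarithmic slope along $w$ equal to minus the order of its reduction at $w$. This gives the formula in (1), whose right side does not depend on the choice of $u$ and $z$. Together with Hilbert's formula for the different it also gives (2). For the sum in (1), note that $\sum_v\ord_v(d\bar z)=-2$ and $\sum_v\ord_w(\bar\xi)/d_w=|G_y|^{-1}\sum_w\ord_w(\bar\xi)=0$.

Near a marked point the cover is given by $u^l=z$. This is not wild if $p\nmid l$. If $p\mid l$ it is wild, and $\theta$ is a constant multiple of $dz/z$. \qed

\subsection{Discs.}
The first lemma is the usual purity statement.

\begin{lemma}\label{Lem:purity}
Consider the $G$-covers of the disc $|z|\le1$ which are branched at most at $0$, with $p$-regular monodromy, and are not wild at the boundary point. Reduction is an equivalence from these to the $G$-torsors on $\Gm$ which are tame at $0$. It preserves the monodromy at $0$.
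\end{lemma}

{\bf Proof.} Pull back by $z\mapsto z^l$, where $l$ is the prime-to-$p$ part of $|G|$, and keep track of the action of the $l$-th roots of unity. This reduces us to unbranched covers, to be compared with torsors on $\mathbb A^1_k$. The power-bounded functions on such a cover form a finite free algebra over $K^\circ\langle z\rangle$. Its discriminant is a unit of $K\langle z\rangle$, and has norm $1$ since the boundary is not wild. So the algebra is \'etale. Finite \'etale algebras over $k[z]$ lift uniquely to $K^\circ\langle z\rangle$. \qed

\begin{lemma}\label{Lem:disc}
Let $U\subset X$ be an open disc without marked points, attached to a wild point $x$ in the direction $v$. Then $\sigma_v\ge1$. If $\sigma_v=1$, then $y\mapsto P_y$ extends to a $G$-equivariant function on all points over $U$ which is locally constant along segments.
\end{lemma}

{\bf Proof.} First consider a nontrivial connected \'etale Galois cover of $\mathbb A^1_k$, with group $G'\subset G$, genus $g'$, and inertia group $I$ and conductor $\sigma$ at infinity. By \eqref{Eq:cond} and the Hurwitz formula,
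$$2g'-2=|G'|(\sigma-1)-[G':I]\,(1+i(\pi)).$$
Thus $\sigma\ge1$. If $\sigma=1$, then $G'=I$ and $i(\pi)=1$. By \eqref{Eq:cond} we then have $i(\gamma)=1$ for all $\gamma\ne1$. So $G'$ is an elementary abelian $p$-group, and has order $p$.

Let $r=\|dz\|$ be the radius function for a coordinate $z$ on $U$, and put $\rho=\log r-\delta$. The slope of $\rho$ in an inward direction $v'$ is $\sigma_{v'}-1$. By Lemma \ref{Lem:slopes}(1), the slopes of $\rho$ at a wild point of $U$ add up to $0$. By simultaneous semistable reduction, there is a finite graph $\Gamma$ outside which the cover consists of \'etale maps between open discs. If $u$ is a coordinate on such a disc over $U$, then at its wild points $\rho=\log|(\pi u-u)\,dz/du|$, and the function inside has no zeros. So $\rho$ is constant on wild segments outside $\Gamma$.

Suppose that $\rho$ has a negative inward slope at a wild point. Since the slopes add up to $0$, we can keep moving inward with negative slope as long as we are at wild points. This path stays in $\Gamma$, so it reaches a first point $x'$ which is not wild. By Lemmas \ref{Lem:purity} and \ref{Lem:slopes}(2), the residual cover at $x'$ is \'etale over $\mathbb A^1_k$, with conductor strictly between $0$ and $1$. This is impossible. Hence all inward slopes at wild points are nonnegative, and in particular $\sigma_v\ge1$.

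If $\sigma_v=1$, it follows that $\rho$ is constant on every wild segment starting at $x$. Any point of $U$ not on such a segment lies in a closed disc bounded by a first non-wild point $x'$. The conductor at $x'$ is $1$. So each connected component over this closed disc has a stabilizer of order $p$, equal to its inertia group at infinity. Define $P_y$ on the component to be that stabilizer. It agrees with $P_{y'}$ at nearby wild points, by the description of $I_{y'}$ above. \qed

\section{Degeneration in characteristic $p$}
In this section $K$ has characteristic $p$, and $\cC$ is the Cartier operator.

\subsection{The reduction of $\theta$.}
\begin{lemma}\label{Lem:Witt}
Let $y$ be wild. Put $M=\cH(y)$, $L=M^{I_y}$ and $|I_y|=p^s$, and write $\theta=c\,\xi\,dz$ as above. Then $\bar\xi$ lies in the residue field of $L$, and over that field $\cC^s(\bar\xi\,d\bar z)=0$.
\end{lemma}

{\bf Proof.} For a Witt vector $a=(a_0,\ldots,a_{s-1})$ put
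$$|a|=\max_i|a_i|^{p^{s-1-i}},\qquad\omega(a)=\sum_ia_i^{p^{s-1-i}-1}da_i.$$
The norm is ultrametric. The map $\omega$ is additive \cite{Se} and kills the image of the Frobenius $F$. For $a$ with entries in $L$ we have $\|\omega(a)\|\le|a|$. Since $\cC^j(\bar a^{p^j-1}d\bar a)=d\bar a$, it is enough to find such an $a$ with $\|\omega(a)\|=|a|$ and $\theta\approx-\omega(a)$.

By Artin--Schreier--Witt theory, $M=L(b)$ where $a=Fb-b$ has entries in $L$ and $\pi b=b+(0,\ldots,0,1)$. Put $\beta=b_{s-1}$ and $\epsilon=|\pi u-u|<1$. By \eqref{Eq:Taylor} we have $1=|\pi\beta-\beta|\le\epsilon|\beta|$. Thus $|a|=|b|^p\ge\epsilon^{-p}$ for every choice of $b$.

The decomposition $L=\bigoplus_{0\le j<p}L^pz^j$ is orthogonal. Removing the $p$-th power parts of the entries one after another, write $a=Fa'+a''$, where both terms have norm at most $|a|$ and the entries of $a''$ lie in $\bigoplus_{j>0}L^pz^j$. Then $\|\omega(a'')\|=|a''|$. To see this, scale to norm $1$ and reduce: a suitable power of $\cC$ gives $d\bar a''_i\ne0$, where $\bar a_i''$ is the first nonzero entry. Now replace $b$ by $b-a'$, so that $a$ becomes $a'+a''$. If $|a''|>|a'|$, the new vector satisfies $\|\omega(a)\|=|a|$. If not, its norm is at most the $p$-th root of the old norm, which can happen only finitely often. So we can achieve $\|\omega(a)\|=|a|$ without increasing $|a|$.

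We claim that then $\theta\approx-\omega(a)$. The claim makes sense for any cyclic extension of $L$ with purely inseparable residue extension, and we prove it by induction on $s$. Note that it implies $\|\theta\|\le|a|$ for an arbitrary choice of $a$.

Put $\alpha=|a|$ and $\alpha_i=\alpha^{1/p^{s-1-i}}$, so that $|b_i|\le\alpha_i^{1/p}$. Applying $\omega$ to the truncations of $Fb-b=a$ gives
$$db_i=-\omega(a_0,\ldots,a_i)-\sum_{l<i}b_l^{p^{i-l}-1}db_l.$$
If $\|db_l\|\le\alpha_l$ for $l<i$, each term of the last sum has norm less than $\alpha_i^{2/p}\le\alpha_i$. Hence $\|db_i\|\le\alpha_i$ for all $i$, and $d\beta\approx-\omega(a)$.

Let $M'=M^\pi$. Using the orthogonal decomposition $M=\bigoplus_{0\le j<p}M'u^j$, write $\beta=\beta'+\beta''$ with $\beta'\in M'$ and $\beta''$ in the other summands. Then $\beta''$ is a scalar multiple of a parameter and $\pi\beta''-\beta''=1$, so $\theta\approx d\beta''$. A parameter $u'$ of $M'$ has $\|du'\|<\alpha^{1/p}$. This is clear for $s=1$, and for $s>1$ it follows from the induction hypothesis for $M'/L$. Therefore $\|d\beta'\|\le|\beta'|\,\|du'\|<\alpha^{2/p}\le\alpha$, and $\theta\approx d\beta\approx-\omega(a)$. \qed

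\subsection{Totally degenerate curves.}
Suppose that the stable reduction of the pointed curve $X$ is {\em totally degenerate}: the normalization of each component is a line with three special points. Let $\Sigma$ be the skeleton of the stable model, including the legs leading to the marked points. The computation with $\cC$ below is modeled on Wewers' result that special deformation data are logarithmic \cite{We03}.

\begin{proposition}\label{Prop:max}
For any $G$-cover of $X$, no point of $\Sigma$ is wild.
\end{proposition}

{\bf Proof.} Otherwise, since $\delta$ vanishes far out on the legs, its restriction to $\Sigma$ has a positive maximum at some point $x$. Choose three directions $v_1,v_2,v_3$ at $x$ which include those in $\Sigma$. By maximality and Lemma \ref{Lem:disc}, we have $\sigma_{v_j}\ge0$, and $\sigma_v\ge1$ for all other $v$.

Let $\bar\omega=\bar\xi\,d\bar z$ be as in Lemma \ref{Lem:Witt}. The residue field of $L$ is Galois over $k(X_x)$ with group $G_y/I_y$. By Lemma \ref{Lem:theta} this group multiplies $\bar\xi$ by elements of $\FF_p^\times$. Thus $\bar\xi^{p-1}\in k(X_x)$. Put $m_v=(p-1)\sigma_v$ for $v=v_1,v_2,v_3$, and $m_v=(p-1)(\sigma_v-1)$ otherwise. By Lemma \ref{Lem:slopes}(1), the $m_v$ are nonnegative integers with sum $p-1$.

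Let $S$ consist of $v_1,v_2,v_3$ and the points with $m_v\ne0$. Choose a coordinate $z$ on $X_x$ with $\infty\notin S$, and put
$$\Phi=\prod_v(z-v)^{m_v},\qquad\eta_0=\frac{dz}{(z-v_1)(z-v_2)(z-v_3)}.$$
Comparing divisors, we find that up to a constant $\bar\omega=\nu\eta_0$, where $\nu^{p-1}=\Phi$.

Let $V$ be the space of forms on $X_x$ with at most simple poles, all in $S$. For $\eta\in V$ we have $\cC(\nu\eta)=\nu\,\cC(\eta/\Phi)$. The poles of $\eta/\Phi$ have order at most $p$, so $\cC(\eta/\Phi)\in V$. Suppose that $\cC(\eta/\Phi)=0$. Then $\eta/\Phi$ has no residues, and integrating its partial fractions gives $\eta/\Phi=d\phi$ with $\phi(\infty)=0$ and $\deg\phi\le\sum m_v=p-1$. But $d\phi$ vanishes to order at least $p-1$ at $\infty$, so $\phi$ vanishes there to order at least $p$. Hence $\phi=0$ and $\eta=0$.

So $\cC$ maps $\nu V$ injectively to itself, and $\cC^s\bar\omega\ne0$. This contradicts Lemma \ref{Lem:Witt}. \qed

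\subsection{Gluing.}
Let $X_0$ be a totally degenerate stable pointed curve over $k$, and $X$ the geometric generic fiber of a smoothing over $k[[\varpi]]$. Tame covers do not change under extension of algebraically closed fields, so Proposition \ref{Prop:max} applies. After a finite base change, every $G$-cover of $X$ is therefore unramified at the generic points of $X_0$. By purity and Abhyankar's lemma, and because the local fundamental group of $uv=\varpi^m$ is cyclic of order prime to $p$, it extends to a tame admissible cover.

The covers with such a limit are classified by the fundamental group of a graph of groups \cite{Sa}, see also \cite{We99}. That is, they form the groupoid of tame covers of the normalized components of $X_0$, together with an identification, at each node, of the two local torsors which matches one monodromy with the inverse of the other. At a node with monodromy in a class $C$ there are $|G|/|C|$ identifications.

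The form $\lambda(ff')$ is nondegenerate on $\Zr$, and the basis dual to the classes $C$ is $(|G|/|C|)\,C^{-1}$. Define a commutative product $*$ on $\Zr$ by
$$\lambda\bigl((f_1*f_2)f_3\bigr)=H_0(f_1,f_2,f_3).$$
It has unit $1$, since tame covers of $\Gm$ are induced from Kummer covers. In particular $\lambda(f*f')=\lambda(ff')$. By the previous paragraph, the total weight of the covers of $X$ is the contraction of copies of $H_0(\cdot,\cdot,\cdot)$ along the dual graph of $X_0$.

The weighted number of covers is constant on a dense open substack of $\cM_{g,n}$, and each $X_0$ has a smoothing with generic fiber in it. So every graph gives $H_g$. For $(g,n)=(0,4)$ this says that $*$ is associative. Collecting these facts, we get:

\begin{theorem}\label{Th:degeneration}
Every tame $G$-cover of a smoothing of a totally degenerate curve in characteristic $p$ has an admissible limit. The triple $(\Zr,*,\lambda)$ is a commutative Frobenius algebra, and
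$$H_g(f_1,\ldots,f_n)=\lambda(f_1*\cdots*f_n*\Delta^{*g}),\qquad\Delta=\sum_{C\ p\text{-regular}}\frac{|G|}{|C|}\,C*C^{-1}.$$
\end{theorem}

\section{Tails in mixed characteristic}
\subsection{Definitions.}
Fix a subgroup $P=\langle\pi\rangle$ of order $p$, with normalizer $N$ and centralizer $N_0$. It is the only subgroup of order $p$ in $N$. Consequently a $p$-singular element of $N$ lies in $N_0$, its centralizer in $G$ lies in $N$, and its $G$-class meets $N$ in a single $N$-class.

For $h\in N$ write $h^{-1}\pi h=\pi^{\kappa(h)}$. Define $\sigma(h)\in(0,1]\cap\frac1{p-1}\ZZ$ by $\kappa(h)=\zeta_{p-1}^{(p-1)\sigma(h)}$, and put $\deg h=1-\sigma(h)$. The degree induces an injective homomorphism $N/N_0\to\QQ/\ZZ$. If $h$ has order $l$ prime to $p$, the equations
$$z_1^l=z,\qquad u^p-u=z_1^{l\sigma(h)}$$
define a $P\langle h\rangle$-torsor on $\Gm$, with $\pi(z_1,u)=(z_1,u+1)$ and $h(z_1,u)=(\zeta_lz_1,\kappa(h)u)$. Let $E_h$ be the induced $N$-torsor. It has monodromy $h$ at $0$ and conductor $\sigma(h)$ at $\infty$.

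\begin{lemma}\label{Lem:local}
A $G$-torsor over $k((1/z))$ with conductor $\sigma\in(0,1]$ is, after rescaling $z$, the restriction of some $\Ind_N^GE_h$ with $\sigma(h)=\sigma$.
\end{lemma}

{\bf Proof.} We may assume that the Galois group is $D\rtimes\langle h\rangle$, where $D\supset P$ is a cyclic $p$-group and $hz^{1/l}=\zeta_lz^{1/l}$. The quotient of $D$ of order $p$ is given by $u^p-u=\phi$, where $\phi$ is a polynomial in $z^{1/l}$ with exponents prime to $p$. This $\phi$ is an eigenvector of $h$, with eigenvalue in $\FF_p^\times$. So the exponents of $z$ in $\phi$ lie in $\frac1{p-1}\ZZ$ and are congruent modulo $\ZZ$. The largest of them is the first positive upper break. A second break would be at least $p$ times the first \cite[Theorem 1.1]{OP}, hence greater than $1$. So $D=P$, and $\phi$ is a multiple of $z^\sigma$. \qed

\begin{definition}
A {\em tail of type $h$} is a $G$-torsor $E$ on $\Gm$, tame at $0$, together with an isomorphism $E\cong\Ind_N^GE_h$ over $k((1/z))$. Its monodromy at $0$ is denoted $\gamma_E$. For $f\in\Zr$ and $p$-regular $h\in N$ put
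$$(\tau f)(h)=\sum_{E\text{ of type }h}f(\gamma_E).$$
\end{definition}

These are the primitive tails of \cite{Ray,We03}, rigidified at infinity. The sum is finite, because all tails of type $h$ become tame on the fixed curve $E_h$, and tame fundamental groups are finitely generated. Conjugating $h$ changes $E_h$ by a rescaling of $z$, so $\tau f$ belongs to the space $\Zr(N)$ attached to $N$.

{\em For $G=N$ the map $\tau$ is the identity.} Indeed, an $N$-tail modulo $P$ is tame at $0$ and $\infty$, so the monodromy group of the tail has a normal Sylow $p$-subgroup. By the theorem of Katz and Gabber \cite[1.4.1]{Katz}, the torsors on $\Gm$ with this property which are tame at $0$ are equivalent to the torsors over $k((1/z))$. So $E_h$ is the only tail of type $h$.

\begin{definition}
For $d\in[0,1)\cap\frac1{p-1}\ZZ$, let $F_d\subset\Zr$ consist of those $f$ for which $\tau f$ is supported in degrees $\le d$. Let $\tau_df$ be the part of $\tau f$ supported in degree $d$.
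\end{definition}

The spaces $F_d$ are defined over $\QQ$, and the last of them is $\Zr$.

\subsection{Covers with bad reduction.}
Let $K$ have characteristic $0$, and let $X=\PP^1_K$ with $n\ge3$ marked points in distinct residue classes. Its skeleton $\Sigma$ consists of $n$ legs issuing from the Gauss point. A cover is {\em bad} if the Gauss point is wild. The other covers have good reduction, and by \cite[XIII]{SGA1} reduction identifies them with the tame covers of the pointed line over $k$.

By Lemmas \ref{Lem:slopes}(1) and \ref{Lem:disc}, $\delta$ is convex along a leg at each wild point. It is also convex at the other points, where it takes its minimum. Being eventually constant, it is nonincreasing. In particular a cover with a $p$-singular monodromy is bad.

Consider a bad cover. If the $j$-th monodromy is $p$-singular, the whole $j$-th leg is wild, and we put $\sigma_j=0$. Otherwise the leg has a first non-wild point, which bounds a closed disc $D_j$ around the marked point. Let $\sigma_j>0$ be the conductor at infinity of the residual cover there. In both cases $-\sigma_j$ is the last slope of $\delta$ on the wild part of the leg. Adding up Lemma \ref{Lem:slopes}(1) over the wild points of $\Sigma$ gives
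\begin{equation}\label{Eq:vanishing}
\sum_{j=1}^n\sigma_j+\sum_v(\sigma_v-1)=n-2,
\end{equation}
where $v$ runs over the directions leaving $\Sigma$ at wild points. All terms are nonnegative. This is a form of the vanishing cycle formula of \cite{Ray,Ob12}.

\begin{lemma}\label{Lem:exchange}
Let $Y_0$ be a bad cover with $0<\sigma_j\le1$. Let $h$ be attached by Lemma \ref{Lem:local} to its residual cover $E_0$ on $D_j$, and let $Y'$ be its restriction to $X\smallsetminus D_j$. The extensions of $Y'$ across $D_j$ with $p$-regular monodromy correspond bijectively to the tails of type $h$, with the same monodromy. They all have the same discs $D_l$ and the same numbers $\sigma_l$.
\end{lemma}

{\bf Proof.} The last statement follows from the continuity of $\delta$. In particular no extension is wild at the boundary of $D_j=\{|z|\le1\}$. By Lemma \ref{Lem:purity}, such a cover $Y$ of $D_j$ is the same as a torsor $E$ on $\Gm$ which is tame at $0$. It extends uniquely to a slightly larger disc, because finite \'etale covers of the germ at a point $x$ are equivalent to finite \'etale $\cH(x)$-algebras \cite[3.4.1]{Ber}.

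By gluing and GAGA, an extension of $Y'$ amounts to $E$ together with an isomorphism $Y\cong Y_0$ on a thin annulus $1<|z|<1+\epsilon$. Such isomorphisms are sections of the finite cover $\Isom_G(Y,Y_0)$. These are its directions of multiplicity $1$ above the outward direction of $D_j$. Its reduction is $\Isom_G(E,E_0)$, so they are the unramified points of that curve above $\infty$. In other words, they are the isomorphisms $E\cong E_0$ over $k((1/z))$. \qed

\subsection{Comparison with the normalizer.}
The passage from $G$ to $N$ in the next proof is Raynaud's auxiliary cover \cite{Ray}. The idea of measuring tails by means of covers with a $p$-singular monodromy appears, for the symmetric group of degree $p$, in \cite{BO}.

\begin{proposition}\label{Prop:key}
Let $f_j\in F_{d_j}$ for $j=1,\ldots,m$, where $m\ge2$.
\begin{enumerate}
\item If $d_1+d_2\le1$, then $f_1*f_2$ is the regular part of $f_1f_2$.
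\item If $\sum d_j<1$, then $f_1\cdots f_m$ is regular.
\item If $\sum d_j=1$, then $f_1\cdots f_m\in\CC[G]$ and $(\tau_{d_1}f_1)\cdots(\tau_{d_m}f_m)\in\CC[N]$ take the same values on the $p$-singular elements of $N$.
\end{enumerate}
\end{proposition}

{\bf Proof.} Take $n=m+1$, and weight covers by $f_1,\ldots,f_m$ and a further $f\in Z$. We first show that the bad covers having $\sigma_j<1-d_j$ for some $j\le m$ have total weight $0$. Only covers whose first $m$ monodromies are $p$-regular matter. Group them according to the first such $j$, the disc $D_j$, and the restriction $Y'$ to its complement. By Lemma \ref{Lem:exchange}, the weight of a group is $(\tau f_j)(h)/|\Aut Y'|$ times the factors from the other marked points. This is $0$, since $\deg h=1-\sigma_j>d_j$.

So we need only consider bad covers with $\sigma_j\ge1-d_j$ for all $j\le m$. For (1), take $m=2$ and $f$ regular. Then $\sigma_3>0$, so these covers would violate \eqref{Eq:vanishing}. Thus $\lambda(f_1f_2f)=H_0(f_1,f_2,f)$, as required.

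For (2) and (3), let $f$ be the $G$-class of $\gamma^{-1}$, where $\gamma\in N$ is $p$-singular. All covers of nonzero weight are now bad. Those we need to consider satisfy
$$m-\sum d_j\le\sum\sigma_j\le m-1.$$
If $\sum d_j<1$ there are none. Every $p$-singular class meets $N$, so (2) follows.

If $\sum d_j=1$, they are the covers with $\sigma_j=1-d_j$ for all $j\le m$. Let $\cO_G$ be the groupoid of the data obtained from these by retaining only the discs $D_j$ and the restriction $Y^\circ$ to $X^\circ=X\smallsetminus\bigcup_{j\le m}D_j$. By Lemma \ref{Lem:exchange},
\begin{equation}\label{Eq:outer}
\lambda(f_1\cdots f_mf)=\sum_{Y^\circ\in\cO_G}\frac1{|\Aut Y^\circ|}\prod_{j=1}^m(\tau_{d_j}f_j)(h_j),
\end{equation}
where $h_j$ is the type at $D_j$. Define $\cO_N$ in the same way, using the $N$-class of $\gamma^{-1}$.

We claim that induction $\cO_N\to\cO_G$ is an equivalence. For an object of $\cO_G$, all the terms $\sigma_v-1$ in \eqref{Eq:vanishing} vanish. By Lemma \ref{Lem:disc}, $y\mapsto P_y$ extends to an equivariant function on $Y^\circ$ which is constant on connected components. The components on which its value is $P$ form an $N$-cover $Y_P^\circ$ inducing $Y^\circ$. Near $D_j$, the cover $Y^\circ$ is induced from the lift of $E_{h_j}$. Since $P_y=P$ at every wild point of an $N$-cover, $Y_P^\circ$ agrees there with that lift. Gluing in these lifts extends $Y_P^\circ$ to an $N$-cover of $X$, so it is an object of $\cO_N$. This construction is inverse to induction and preserves the types, which proves the claim.

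As $\tau$ is the identity for $N$, the right side of \eqref{Eq:outer} is also the value of \eqref{Eq:outer} for the group $N$ and the elements $\tau_{d_j}f_j$. The two left sides are the values at $\gamma$ of the two products in (3), each divided by the order of the centralizer of $\gamma$. That centralizer is the same in $G$ and in $N$. \qed

\section{Brauer trees}
\subsection{Blocks.}
We use the following results of Brauer and Dade; see \cite{Da} and \cite[Chapters IV, V and VII]{Fe}.
\begin{enumerate}
\item The block idempotents $1_B$ are regular, and $\Zr=\bigoplus_B\Zr_B$ with $\Zr_B=1_B\Zr$. The dimension of $\Zr_B$ is the number $e_B$ of simple modules in $B$.
\item For $B$ of positive defect, the irreducible characters are distributed among the vertices of a tree whose edges are the simple modules. A character reduces modulo $p$ to the sum of the edges at its vertex. If $\hat\chi_i$ is the sum of the $\mu_i$ characters at $i$, then $\hat\chi_i+\hat\chi_j$ is projective for each edge $ij$, and so vanishes on $p$-singular elements.
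\item The blocks of $G$ of positive defect are in bijection with the blocks of $N$, by a bijection preserving $e$. The block idempotents of $N$ are supported on $N_0$.
\end{enumerate}

Let $B$ have positive defect, and put $r_i=\varepsilon_i\chi_i(1)$. Let $\cA_B\subset1_BZ$ be the subalgebra of elements $f$ which act by a single scalar $f[i]$ in all the representations at each vertex $i$. Thus $\cA_B\cong\CC^{e+1}$ contains $\Zr_B$, and for $f\in\cA_B$
\begin{equation}\label{Eq:inversion}
f(\gamma)=\frac1{|G|}\sum_ir_i\,f[i]\,\varepsilon_i\hat\chi_i(\gamma^{-1}).
\end{equation}
On $p$-singular elements the function $\varepsilon_i\hat\chi_i$ does not depend on $i$. It is not identically zero there, since $\Zr_B\ne\cA_B$. Hence $\Zr_B$ is the kernel of
$$\ell_B(f)=\sum_ir_if[i].$$
The form $\ell_B(ff')$ is nondegenerate on $\cA_B$, and $\Zr_B$ is the orthogonal complement of $1_B$. It follows that
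\begin{equation}\label{Eq:R}
R=\{f\in\Zr:f\Zr\subset\Zr\}
\end{equation}
is the span of all the block idempotents. Its codimension in $\Zr$ is $\sum(e_B-1)$, which is the same for $G$ and for $N$.

\subsection{The graded algebra.}
Let $V_d\subset\Zr(N)$ be the part supported in degree $d$, and $V=\bigoplus_{d>0}V_d$. By Proposition \ref{Prop:key}(2) we have $F_0\subset R$. For the group $N$ we have $F_0=V_0$, which contains the block idempotents, so there equality holds. Thus $\dim V=\dim\Zr/R$. Since $\tau$ embeds $\Zr/F_0$ in $V$, we conclude that
\begin{equation}\label{Eq:graded}
F_0=R,\qquad\tau_d:F_d/F_{<d}\stackrel{\sim}{\longrightarrow}V_d\quad(d>0).
\end{equation}

\begin{lemma}\label{Lem:mult}
Let $f\in F_d$ and $f'\in F_{d'}$, with $0<d+d'<1$. Then $ff'\in F_{d+d'}$, and $\tau_{d+d'}(ff')=(\tau_df)(\tau_{d'}f')$.
\end{lemma}

{\bf Proof.} Let $c>0$ and $0\ne\phi\in V_c$. By \eqref{Eq:R} for $N$, there is a homogeneous $\phi'\in\Zr(N)$ such that $\phi\phi'$ is not regular. The $p$-singular elements have degree $0$, so $\phi'\in V_{1-c}$. By \eqref{Eq:graded} we can write $\phi'=\tau_{1-c}f''$ with $f''\in F_{1-c}$.

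The product $ff'$ is regular by Proposition \ref{Prop:key}(2). Let $c$ be minimal with $ff'\in F_c$, and suppose that $c>d+d'$. Choose $f''$ as above for $\phi=\tau_c(ff')$. Then $ff'f''$ is not regular, by part (3) of the proposition for two factors. But it is regular by part (2) for three factors. This contradiction shows that $ff'\in F_{d+d'}$.

Now put $c=d+d'$ and $\phi=\tau_c(ff')-(\tau_df)(\tau_{d'}f')\in V_c$. Part (3), for two and for three factors, shows that $\phi\,\tau_{1-c}f''$ is regular for all $f''\in F_{1-c}$. Hence $\phi=0$. \qed

In particular multiplication by $1_B$ preserves the filtration, and under \eqref{Eq:graded} it becomes multiplication by $\tau_0(1_B)$. These operators are complementary projectors on $V$, of ranks $e_B-1$. Each $\tau_0(1_B)\in V_0$ is a combination of block idempotents of $N$, so each image is a sum of some of the spaces $1_bV$, which have dimensions $e_b-1$. The groups $G$ and $N$ have equally many blocks with $e>1$. Therefore, for each $B$ with $e_B>1$, the image is $1_bV$ for a single block $b$ of $N$, and $e_b=e_B$.

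\begin{lemma}\label{Lem:star}
Let $b$ be a block of $N$ with $e>1$. There is $\phi\in1_bV_{1/e}$ such that $\phi,\ldots,\phi^{e-1}$ is a basis of $1_bV$ and $\phi^e$ is not regular.
\end{lemma}

{\bf Proof.} The cyclic group $\Lambda=\Hom(N/N_0,\CC^\times)$ acts on the center of $\CC[N]$ by twisting, and the eigenspaces are the parts of fixed degree. It fixes $1_b$, so it acts on the Brauer tree and on $\cA_b$. It does not change values on $p$-singular elements. Hence it preserves the signs $\varepsilon_i$ and acts trivially on $\cA_b/\Zr_b$. Its invariants in $\Zr_b$ are $1_bV_0=\CC1_b$. So it has two orbits on the vertices, namely the two sign classes.

A group acting on a finite tree and preserving the signs fixes a vertex. Thus one orbit is a point and the other has $e$ elements. It follows that $1_bV$ has dimension $1$ in each degree $j/e$, $0<j<e$. In degree $1/e$ it is spanned by an element $\phi$ which is $0$ at the fixed vertex and runs through the $e$-th roots of unity on the other orbit. Its powers are nonzero, and $\ell_b(\phi^e)$ is a sum of numbers $r_i$ of the same sign. \qed

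\subsection{The parameters.}
Let $B$ be a block of $G$ with $e>1$. Choose $t\in1_BF_{1/e}$ with $\tau_{1/e}t\ne0$. It is unique up to replacing it by $at+a'1_B$, and we can take it with coefficients in the field $\QQ_B$ generated by the coefficients of $1_B$. Put $t_i=t[i]$.

By Lemmas \ref{Lem:mult} and \ref{Lem:star}, we have $t^j\in F_{j/e}$ for $j<e$, and $1_B,t,\ldots,t^{e-1}$ is a basis of $\Zr_B$. By Proposition \ref{Prop:key}(3), $t^e$ is not regular. Thus $t$ generates $\cA_B$, and the $t_i$ are distinct. The equations $\ell_B(t^j)=0$ for $j<e$ are \eqref{Eq:moments}.

Let $h\in N$ be $p$-regular with $\sigma(h)=1/e$, and define $t'\in\cA_B$ by
\begin{equation}\label{Eq:tailsum}
t'[i]=\varepsilon_i\sum_{E\text{ of type }h}\hat\chi_i(\gamma_E^{-1}).
\end{equation}
By \eqref{Eq:inversion}, $\ell_B(t'f)=|G|\,(\tau f)(h)$ for $f\in\Zr_B$. This vanishes for $f=t^j$ with $j\le e-2$. The orthogonal complement of these elements is spanned by $1_B$ and $t$, so $t'=at+a'1_B$. We have $a\ne0$ exactly when $(\tau t^{e-1})(h)\ne0$, which holds for some $h$. This gives:

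\begin{theorem}\label{Th:parameters}
Let $B$ be a block with $e>1$. The numbers $t_0,\ldots,t_e$ are algebraic and distinct, and satisfy \eqref{Eq:moments}. Every automorphism of $\overline\QQ$ over $\QQ_B$ permutes them as it permutes the characters. Up to an affine transformation they are the sums \eqref{Eq:tailsum}, for any $h$ such that these sums are not all equal, and such an $h$ exists.
\end{theorem}

For a block of positive defect with $e=1$ we put $t_0=0$ and $t_1=1$. In all cases let $Q=\prod(T-t_i)$. Expanding $A_1$ at infinity shows that \eqref{Eq:moments} is equivalent to
\begin{equation}\label{Eq:degrees}
A_1=c_B/Q,\qquad\text{that is,}\qquad\varepsilon_i\chi_i(1)=\frac{c_B}{\prod_{j\ne i}(t_i-t_j)},
\end{equation}
for a constant $c_B\ne0$.

\begin{remark}
After setting $t_0=0$, the system \eqref{Eq:moments} consists of equations of degrees $1,\ldots,e-1$ in $\PP^{e-1}$. Solutions with distinct $t_i$ are isolated, as the Jacobian matrix is of Vandermonde type. So there are at most $(e-1)!$ of them.
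\end{remark}

\subsection{The formula.}
By Proposition \ref{Prop:key}(1) we have $1_B*f=1_Bf$. So the Frobenius algebra of Theorem \ref{Th:degeneration} is the product of the $\Zr_B$, and a block of defect zero contributes to $H_g$ its usual term in \eqref{Eq:Frob}.

Let $B$ have positive defect. On $\cA_B$ we have $\lambda(f)=|G|^{-2}\sum\mu_ir_i^2f[i]$. The polynomial $\Pi=QW$ has degree $e$, and $\Pi(t_i)=c_B/(\mu_ir_i)$ by \eqref{Eq:degrees}. Hence $\lambda(\Pi(t)f)=c_B|G|^{-2}\ell_B(f)$. This vanishes on $\Zr_B$, so the regular part of $\Pi(t)$ is $0$.

If $e>1$, Proposition \ref{Prop:key}(1) shows that $t^{*j}=t^j$ for $j<e$, and that $t^{*e}$ is the regular part of $t^e$. Therefore
$$(\Zr_B,*)\cong\CC[T]/(\Pi),$$
where $\phi(t)$ corresponds to $\phi(T)$ whenever $\deg\phi<e$. This also holds, trivially, for $e=1$. It remains to describe $\lambda$, $\Delta$ and the classes in this algebra.

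For $\deg\phi<e$, the form $\phi A_1^2\,dT/W$ has residue $\mu_ir_i^2\phi(t_i)$ at $t_i$ and no residue at infinity. So
$$\lambda(\phi)=-\frac1{|G|^2}\sum_{W(c)=0}\Res_{T=c}\frac{\phi A_1^2\,dT}{W}.$$
The right side depends only on $\phi$ modulo $\Pi$, so this holds for all $\phi$. The element $\Delta$ is characterized by the property that $\lambda(\Delta*\phi)$ is the trace of multiplication by $\phi$. That trace is $\sum_c\Res\phi\,W'\,dT/W$, so $\Delta$ corresponds to $-|G|^2W'/A_1^2$. Finally let $C$ be the class of a $p$-regular $\gamma$. We have $\sum\varepsilon_i\chi_i(\gamma)=0$, so $|C|A_\gamma/A_1$ is a polynomial of degree less than $e$. Its value at $t_i$ is $|C|\chi_i(\gamma)/\chi_i(1)$, so it corresponds to $1_BC$.

Substituting in Theorem \ref{Th:degeneration}, we arrive at the main result.

\begin{theorem}\label{Th:main}
Let $G$ be a finite group with cyclic Sylow $p$-subgroups, let $C_j$ be the classes of $p$-regular elements $\gamma_j$, and let $2g-2+n>0$. Then
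$$H_g(C_1,\ldots,C_n)=|G|^{2g-2}\,|C_1|\cdots|C_n|\sum_BS_B,$$
where $B$ runs over the $p$-blocks of $G$. For a block $\{\chi\}$ of defect zero, $S_B=\chi(\gamma_1)\cdots\chi(\gamma_n)/\chi(1)^{2g-2+n}$. For the other blocks, with $A_\gamma$ and $W$ as in \eqref{Eq:AW},
$$S_B=-\sum_{W(c)=0}\Res_{T=c}\ \frac{A_{\gamma_1}\cdots A_{\gamma_n}}{A_1^{\,2g-2+n}}\,\frac{(-W')^g\,dT}{W},$$
the sum being over $c\in\CC$. A simple zero $c$ contributes $\psi_c(\gamma_1)\cdots\psi_c(\gamma_n)/\psi_c(1)^{2g-2+n}$.
\end{theorem}

Summing $|G|\,H_g$ over all choices of classes gives the number of homomorphisms from the tame fundamental group of the generic curve to $G$. The theorem applies to all subgroups of $G$, so M\"obius inversion gives the number of surjections. In particular it decides whether $G$ is a quotient of that fundamental group.

\begin{corollary}\label{Cor:bad}
The weighted number of three-point $G$-covers in characteristic $0$ with $p$-regular monodromy classes $C_1,C_2,C_3$ and bad reduction is
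$$-\frac{|C_1||C_2||C_3|}{|G|^2}\sum_B\Res_{T=\infty}\frac{A_{\gamma_1}A_{\gamma_2}A_{\gamma_3}\,dT}{A_1W},$$
where $B$ runs over the blocks of positive defect.
\end{corollary}

{\bf Proof.} The residues of this form at the $t_i$ add up to the part of the sum in \eqref{Eq:Frob} belonging to $B$. Those at the zeros of $W$ add up to $-S_B$. \qed

\section{Covers with groups $\SL_2(2^a)$ and $M_{11}$}
The character values used here are those of \cite{Atlas}.

{\sc Case 1:} $G=\SL_2(q)$, where $q=2^a\ge4$ and $p^m$ exactly divides $q+1$, $m\ge1$.

Only the principal block has $e>1$. Its vertices have degrees $q-1$, $q$ and $1$, and the first carries $(p^m-1)/2$ characters. By \eqref{Eq:moments} the parameters are $0$, $1$ and $q$. The two functions $\psi_c$ belong to the roots of
$$p^mc^2-\tfrac12(p^m+1)(q+1)\,c+q=0.$$
For $q=4$ and $p=5$, so that $G$ is the alternating group on $5$ letters, they lie in $\QQ(\sqrt{145})$. We find $H_2=1159$, against $4769$ in characteristic $0$. After M\"obius inversion, the generic curve of genus $2$ in characteristic $5$ has $316$ connected \'etale Galois covers with this group, against $2016$.

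\begin{remark}
Here is a numerical check, not used in the proofs. For the double cover of this group, Theorem \ref{Th:main} gives $H_2=5896$. This leads to $5500$ absolutely irreducible representations of the fundamental group of rank $2$ over $\FF_5$ with trivial determinant. These correspond to the stable bundles fixed by Frobenius pullback. On the moduli space $\PP^3$, Frobenius pullback is given by forms of degree $25$, with $80$ base points of multiplicity $125$ (see \cite{Os06}), and it has $776$ fixed points on the Kummer surface. Indeed $1+25+25^2+25^3-80\cdot125-776=5500$.
\end{remark}

{\sc Case 2:} $G=M_{11}$, $p=11$.

The principal block has $e=5$ and signed degrees $1,45,-10,-10,-10,-16$, the last vertex carrying two characters. The other blocks have defect zero. Normalize the parameters of $16$ and $45$ to be $0$ and $1$. The parameter $x$ of the trivial character is rational by Theorem \ref{Th:parameters}. The equations \eqref{Eq:moments} say that the three remaining parameters satisfy
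$$\prod(1-t_is)\equiv(1-xs)^{1/10}(1-s)^{9/2}\mod s^5.$$
The coefficient of $s^4$ gives $(x-5)(551x^3-665x^2+6125x+13125)=0$, and the cubic has no rational root. So the parameters are as follows.
$$\begin{array}{c|cccccc}
\chi_i(1)&1&10&45&16&10&10\\ \hline
t_i&5&3&1&0&1+\sqrt{-2}&1-\sqrt{-2}
\end{array}$$
As the theorem requires, the last two characters have field of values $\QQ(\sqrt{-2})$. The five functions $\psi_c$ belong to the roots of
$$11c^5-99c^4+308c^3-440c^2+297c-45=0.$$

Denote by $8A$ the class on which the character with parameter $1+\sqrt{-2}$ takes the value $\sqrt{-2}$. Which class of elements of order $8$ this is depends on the choice of $\zeta_8$. By Corollary \ref{Cor:bad}, the number of three-point covers with bad reduction at $11$ is the coefficient of $s^5$ in $2(1-13s+64s^2)\,m_{C_1}m_{C_2}m_{C_3}$, where
\begin{gather*}
m_{2A}=s^3,\quad m_{3A}=s^2+6s^3,\quad m_{4A}=s^2+9s^3,\quad m_{8B}=2s^2+15s^3,\\
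m_{5A}=s+5s^2+25s^3,\quad m_{6A}=s+6s^2+27s^3,\quad m_{8A}=s+4s^2+16s^3.
\end{gather*}
For instance, exactly $6$ of the $14$ covers of type $(8A,8A,8A)$ have good reduction, whereas all $14$ covers of type $(8B,8B,8B)$ do.

\begin{remark}
Theorem \ref{Th:parameters} has a consequence which can be read off any character table. Take the principal block, with $e>1$ odd, and multiply the equations \eqref{Eq:degrees}. The discriminant of $Q$ is then $(-1)^{(e+1)/2}\prod\varepsilon_i\chi_i(1)$ up to a rational square. So the degrees alone determine the sign of the Galois action on the vertices. For $M_{11}$ and $M_{22}$ at $11$, and $M_{23}$ at $23$, one gets $-2$, $-7$ and $165$. The conjugate pairs of vertices involve $\sqrt{-2}$ in the first case, $\sqrt{-7}$ in the second, and $\sqrt{-7},\sqrt{-7},\sqrt{-11},\sqrt{-15}$ in the third.
\end{remark}

\subsection{Speculations about dessins.}
By \eqref{Eq:degrees}, the rational function
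$$\beta_B(T)=\prod_i(T-t_i)^{\varepsilon_i\chi_i(1)}$$
has logarithmic derivative $c_B/Q$. So it is branched only over $0$, $1$ and $\infty$. The inverse image of the negative real axis is a plane tree with multiple edges, whose vertices are the $t_i$. For $M_{11}$ it is the Brauer tree, and the multiplicities $1,9,10,10,16$ of its edges are the dimensions of the simple modules.

We expect that it is always the planar Brauer tree, for a choice of prime above $p$ compatible with the roots of unity $\zeta_l$. We have no proof of this, and nothing above depends on it. It would single out the parameters without reference to tails. In the other direction, it would recover the Brauer tree from the character table and the tails of conductor $1/e$.

\end{document}
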